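\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\proof}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newcommand{\pr}{\mathrm{Prob}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}
\title{The size of the jump in the one-dimensional\\
$1/|x-y|^2$ Ising and percolation models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Ising model and independent bond percolation on $\Z$ with couplings
$\beta J(|x-y|)$, where $J>0$ and $n^2J(n)\to1$. In both models the order parameter
$\theta(\beta)$, that is, the spontaneous magnetization or the density of the infinite
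cluster, jumps at the critical point $\beta_c$. Aizenman and Newman, and Aizenman,
Chayes, Chayes and Newman, proved that $\beta_c\theta(\beta_c)^2\geq1$. Renormalization
group calculations going back to Anderson, Yuval and Hamann predict equality. We prove
that $\beta_c\theta(\beta_c)^2=1$ in both models, for every such $J$. The main step is
to show that at every $\beta$, including $\beta_c$, a long interval with free boundary
conditions contains, with high probability, a cluster of density $\theta(\beta)+o(1)$.
\end{abstract}

\section{Introduction}
A one-dimensional system in which two points at distance $n$ interact with strength
$n^{-s}$ can order when $1<s\leq2$, and cannot when $s>2$. The borderline $s=2$ is of
interest for two reasons. The first is that the Ising model with this interaction
describes the Kondo problem \cite{ayh}. The second is its unusual phase transition.
Thouless \cite{thouless} argued in 1969 that the magnetization cannot vanish
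continuously. The existence of a transition was proved by Fr\"ohlich and Spencer
\cite{fs} for the Ising model, and by Newman and Schulman \cite{ns} for percolation.
The jump was proved by Aizenman and Newman \cite{an} for percolation, and by Aizenman,
Chayes, Chayes and Newman \cite{accn} for Ising and Potts models. They showed that the
order parameter $\theta$ satisfies either $\theta=0$ or $\beta\theta^2\geq1$.
Duminil-Copin, Garban and Tassion \cite{dgt} later gave short proofs of the transition
and of the jump.

These theorems bound the jump only from below. The renormalization group analysis of
\cite{ayh,ay,cardy} predicts that $\beta\theta^2$ equals $1$ at the critical point,
whatever the interaction is at short distances. This is the one-dimensional counterpart
of the universal jump at a Kosterlitz--Thouless transition, and it agrees with the
simulations of Luijten and Me{\ss}ingfeld \cite{lm}. The closest rigorous results we know
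are those of \cite{ns} and of Imbrie and Newman \cite{in}. They show that $\beta_c\to1$
as the nearest neighbor coupling tends to infinity, which gives the equality in that
limit. We know of no earlier proof for any fixed interaction.

In this paper we prove the equality for the Ising model and for percolation. One has to
show that if $\beta\theta(\beta)^2>1$, then order survives a small decrease of $\beta$.
The renormalization schemes of \cite{ns,in,dgt} can do this, provided that a
{\em finite} interval with free boundary conditions already contains a cluster of
density close to $\theta(\beta)$. The difficulty is to find this cluster at $\beta_c$,
without increasing $\beta$. For percolation with $d<s<2d$ in dimension $d$, results of
this kind are due to Berger \cite{berger}, Biskup \cite{biskup}, and Moreno Alonso and
Komj\'athy \cite{mk}. There the number of edges between two large blocks grows like a
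power of their size. The recent work of Pei \cite{pei} on critical percolation with
faster decay also leaves out the borderline exponent. For the Ising model, Raoufi
\cite{raoufi} proved that every translation invariant Gibbs state is a mixture of the
plus and minus states. His theorem describes a fixed window in a growing interval,
whereas we need to control the whole interval.

Our argument has parallels with the treatment of the case $s=2d$ by Coppersmith, Gamarnik and
Sviridenko \cite{cgs}, in their work on the diameter of a percolation graph. Their idea
is that two blocks whose sizes are comparable to their distance are joined with a
probability that stays away from $0$ and $1$ at all scales. So each scale yields a fixed
gain, and the gains accumulate. Conversely, a block can be deprived of its long edges at
a fixed cost, and when $\beta$ is small there are many cut points. All three
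consequences have counterparts here. The fixed cost lets us remove the interaction on a long range of scales.
Cut points, which the ordered system itself does not have, exist in the sparse set that
carries the influence of the boundary, and they let us pass to a finite interval.
Finally we restore the removed scales, and the accumulated gain produces a single large
cluster. Other borrowed tools are credited where they appear.

\section{Model and the main result}
Fix $J:\{1,2,\ldots\}\to(0,\infty)$ with $n^2J(n)\to1$, and write $J_{xy}=J(|x-y|)$.
Let $\beta>0$ and $q\in\{1,2\}$. For a finite interval $\Lambda\subset\Z$, open each pair
$\{x,y\}\subset\Lambda$ independently with probability $1-e^{-\beta J_{xy}}$, and
reweight the outcome by $q$ to the power of the number of clusters. The result is the
free random cluster measure $\phi_\Lambda$. Let $\cC_N$ be a largest cluster under
$\phi_{[1,N]}$.

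For $q=1$, $\phi_\Lambda$ is the restriction of an independent percolation graph $G$ on
$\Z$, and $\theta(\beta)$ is the probability that the cluster of $0$ in $G$ is infinite.

For $q=2$, given a range $R\leq\infty$ and a field $h\geq0$, let $\mu^0_{\Lambda,R,h}$ be
the measure on $\{-1,1\}^\Lambda$ with weights proportional to
\[
\exp\Big(\frac\beta2\sum_{x<y\leq x+R}J_{xy}\sigma_x\sigma_y
+h\sum_{x\in\Lambda}\sigma_x\Big),
\]
the first sum being over pairs in $\Lambda$. For $\mu^+_{\Lambda,R,h}$ we set
$\sigma=1$ outside $\Lambda$ and sum over the pairs that meet $\Lambda$. Expectations are
written $\av{\cdot}^0_{\Lambda,R,h}$ and $\av{\cdot}^+_{\Lambda,R,h}$, and
$M_I=\sum_{x\in I}\sigma_x$. The spontaneous magnetization is
$\theta(\beta)=\lim_{r\to\infty}\av{\sigma_0}^+_{[-r,r],\infty,0}$. Giving independent
uniform signs to the clusters of $\phi_\Lambda$ produces $\mu^0_{\Lambda,\infty,0}$. This
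is the Edwards--Sokal coupling \cite{grimmett}.

In both cases let $\beta_c=\inf\{\beta:\theta(\beta)>0\}$. It is known
\cite{fs,ns,an,accn} that
\begin{equation}\label{known}
0<\beta_c<\infty\qquad\mbox{and}\qquad\beta_c\,\theta(\beta_c)^2\geq1 .
\end{equation}

\begin{theorem}\label{main}
Let $I_N\subset[1,N]$ be any sequence of intervals. The limits below are in probability,
as $N\to\infty$.
\begin{enumerate}
\item For $q=2$ and every $\beta$, $(|\cC_N\cap I_N|-\theta(\beta)|I_N|)/N\to0$. Also
$|M_{[1,N]}|/N\to\theta(\beta)$ under $\mu^0_{[1,N],\infty,0}$.
\item For $q=1$ and every $\beta$, $(|\cC_N\cap I_N|-\theta(\beta)|I_N|)/N\to0$.
\item For $q=1$ and for $q=2$, $\ \beta_c\,\theta(\beta_c)^2=1$.
\end{enumerate}
\end{theorem}

If the Ising weight is written as $\exp(K\sum_{x<y}J_{xy}\sigma_x\sigma_y)$, then Part 3
says that the magnetization at the critical coupling $K_c$ is exactly $(2K_c)^{-1/2}$.

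Until Section \ref{critical}, $\beta$ is fixed, $\theta=\theta(\beta)$, and constants may
depend on $\beta$ and $J$. We put $b=2\beta\sup_nn^2J(n)$. The {\em profile} of a function
on an interval $B\subset\Z$ is the step function on $[0,1]$ obtained by rescaling $B$.
Profiles are viewed in the unit ball of $L^\infty[0,1]$ with the weak-$*$ topology. This
space is compact and metrizable, and a bilinear form with a bounded kernel is jointly
continuous on it.

\section{Cut points and the gain per scale}
This section contains the two estimates common to both models. The first resembles the cut
point argument of \cite{cgs}. As in \cite{an}, it does not need $\beta$ to be small, but
only that few vertices have an extended cluster. It assumes nothing about where these
vertices lie. The recursion in the proof resembles that of Gou\'er\'e \cite{gouere}. A
path {\em crosses} an interval $I$ if it joins a vertex to the left of $I$ to a vertex to
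the right of $I$.

\begin{lemma}\label{cut}
There is $\eps_0>0$, and for each integer $r\geq1$ there is $c_r\in(0,1)$, with the
following property. Let $R\geq r$. Consider independent percolation on $\Z$ with edge
probabilities $p_{xy}\leq1-e^{-b/|x-y|^2}$, and $p_{xy}=0$ for $|x-y|>R$. Let $d_x$ be the
probability that $x$ is connected to a vertex at distance more than $r$ from $x$. If
$\sum_{x\in I}d_x\leq\eps_0|I|$, then
\[
\pr\{\mbox{an open path crosses }I\}\leq2e^{-c_r|I|/R}.
\]
\end{lemma}

\proof Only the vertices within $R+r$ of $I$ matter. Replace each edge by two independent
opposite arcs, each open with probability $p_{xy}$. The law of the set reachable from a
given set does not change, because exploring it examines each pair in at most one
direction. Call an arc $x\to y$ with $x<y$ {\em useful} if it is open and some vertex at
distance more than $r$ from $y$ is reachable from $y$. The second condition depends only
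on arcs with tail in $[y-r,y+r]$ and head different from $y$. So the arc is useful with
probability $p_{xy}d_y$. Say that it {\em covers} $z$ if $x\leq z<y$. If a directed open
path crosses $I$ from left to right, then every $z\in I$ at distance more than $R+r$ from
the right end of $I$ is covered by a useful arc.

Put $\eps_1=1/(128b)$ and $\eps_0=\eps_1/24$. Call $z\in I$ {\em light} if
$\sum_{y\in I,\,|y-z|\leq n}d_y\leq\eps_1n$ for all integers $n\geq1$. The other points are
covered by intervals $[z-n,z+n]$ violating this bound, and we may pass to a subcover in
which no point lies in three intervals. Hence there are at most
$6\eps_0|I|/\eps_1=|I|/4$ such points.

A {\em cell} of level $k$ is an interval $[i4^k,(i+1)4^k)$. Let $k_0$ and $k_1$ be the
least integers with $4^{k_0-1}>r$ and $4^{k_1-1}>R$. We use only the cells of level $k_1$
that lie in $I$ together with both neighboring cells, and their subcells of level at
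least $k_0$. For such a cell $Q$, let $g(Q)$ be its fraction of light points. Let $E_Q$ be
the event that some point of $Q$ is covered by no useful arc of length at most $|Q|/4$.
This event is decreasing and depends on arcs whose tails are at distance less than
$|Q|/2$ from $Q$. So the events of pairwise nonadjacent cells of one level are independent.
We claim that
\begin{equation}\label{cell}
\pr\{E_Q\}\geq c\,g(Q),\qquad\mbox{where }
c=\tfrac12\exp\Big(-b\sum_{n\leq4^{k_0}}\frac1n\Big).
\end{equation}
At level $k_0$ it suffices to close the arcs of length at most $|Q|/4$ over one point.
Let $Q$ have a higher level, and assume $g(Q)>0$. An arc of length in $(|Q|/16,|Q|/4]$
that covers a point of $Q$ has its head in $I$, within $2|Q|$ of a light point. The
expected number of useful arcs of this kind is therefore at most
$2\eps_1|Q|\cdot16b/|Q|=1/4$. Among the four children of $Q$ there are two nonadjacent
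ones whose fractions satisfy $g'+g''\geq2g(Q)$. By the Harris inequality and induction,
\[
\pr\{E_Q\}\geq\tfrac34\big(1-(1-cg')(1-cg'')\big)
\geq\tfrac34\cdot\tfrac34\,c\,(g'+g'')\geq c\,g(Q).
\]
This proves (\ref{cell}).

Take $c_r=c/400$. If $|I|<256R$, the asserted bound exceeds $1$. Otherwise, as
$4^{k_1}\leq16R$, our cells of level $k_1$ contain at least $|I|/2$ light points. So the
sum of $g(Q)$ over either the even or the odd ones is at least $|I|/(64R)$. A crossing
requires all their events $E_Q$ to fail, and this has probability at most
$e^{-c|I|/(64R)}$. \qed

The second estimate says that a profile which is not fully ordered loses a fixed amount
of energy at each scale. It is a quantitative form of the known fact that a two-valued
function in $H^{1/2}$ is constant \cite{brezis}. For $X:[0,1]\to[-\theta,\theta]$ and
$0<\tau<1$, put
\[
\Delta_\tau(X)=\iint_{v-u>\tau}\frac{\theta^2-X(u)X(v)}{(v-u)^2}\,du\,dv\geq0 .
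\]
Let $\Phi(\delta,\tau)$ be the infimum of $\Delta_\tau(X)$ over those $X$ with
$|\int X|\leq\theta-\delta$.

\begin{lemma}\label{gain}
For $0<\delta\leq\theta$, we have $\Phi(\delta,\tau)\to\infty$ as $\tau\to0$.
\end{lemma}

\proof For $x,y,z\in[-\theta,\theta]$ we have
$\theta^2-xz\leq(\theta^2-xy)+(\theta^2-yz)$, as one checks at $y=\pm\theta$. Hence
$f(s)=\int_0^{1-s}(\theta^2-X(u)X(u+s))\,du$ satisfies $f(s)\leq kf(s/k)$ for all integers
$k\geq1$. Also $0\leq f\leq2$, and $\int_0^1f=(\theta^2-(\int X)^2)/2\geq\delta^2/2$. With
$n=\lceil8/\delta^2\rceil$ we get, for every $j\geq0$,
\[
\int_{n^{-j-1}}^{n^{-j}}\frac{f(s)}{s^2}\,ds
=\int_{1/n}^1\frac{n^jf(s/n^j)}{s^2}\,ds\geq\int_{1/n}^1f(s)\,ds\geq\frac{\delta^2}4 .
\]
Thus $\Delta_\tau(X)=\int_\tau^1f(s)s^{-2}ds\geq\lfloor\log_n(1/\tau)\rfloor\,\delta^2/4$.
\qed

\section{Case $q=2$}
We use the following standard facts about summable ferromagnetic interactions; see
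\cite{ellis}. By the Griffiths inequalities, spin correlations are nonnegative and
increase with nonnegative couplings and fields. All our measures satisfy the FKG
inequality, and $\mu^+_{\Lambda,R,h}$ is stochastically decreasing in $\Lambda$ and
increasing in $h$. The infinite volume plus state is ergodic. For $h>0$ the Gibbs state is
unique, so
\begin{equation}\label{unique}
\lim_{w,R\to\infty}\av{\sigma_0}^0_{[-w,w],R,h}\geq\theta .
\end{equation}
Finally, by the GHS inequality \cite{ghs}, $\av{\sigma_x}$ is a concave function of
$h\geq0$, for free and for plus boundary conditions. Hence, for $h>0$ and
$0<\lambda<1$,
\begin{equation}\label{concave}
\av{\sigma_x}_{\Lambda,R,\lambda h}\geq\lambda\av{\sigma_x}_{\Lambda,R,h},\qquad
\sum_{y}\mathrm{Cov}(\sigma_x,\sigma_y)=\frac{\partial}{\partial h}
\av{\sigma_x}_{\Lambda,R,h}\leq\frac1h .
\end{equation}
The covariances are nonnegative, so $\Var(M_I)\leq|I|/h$.

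\subsection{Upper bound}
Given $\delta>0$, choose $r$ and then $a>0$ with
$\av{\sigma_0}^+_{[-r,r],\infty,a}\leq\theta+\delta/2$. Let $I\subset[1,N]$ and
$R\leq\infty$. The derivative in $t$ of $\log\av{e^{tM_I}}^0_{[1,N],R,0}$ is the mean of
$M_I$ when a field $t$ acts on $I$. For $0\leq t\leq a$ it is at most
$(\theta+\delta/2)|I|$, by the Griffiths inequalities. Markov's inequality and symmetry
give
\begin{equation}\label{upper}
\mu^0_{[1,N],R,0}\{|M_I|\geq\theta|I|+\delta N\}\leq2e^{-a\delta N/2}.
\end{equation}
In the Edwards--Sokal coupling, given the clusters, $M_I\geq|\cC_N\cap I|$ with
probability at least $1/4$. Therefore
\begin{equation}\label{upperC}
\phi_{[1,N]}\{|\cC_N\cap I|\geq\theta|I|+\delta N\}\to0,
\quad\mbox{uniformly over intervals }I .
\end{equation}
This proves Part 1 when $\theta=0$. From now on $\theta>0$.

\subsection{Lower bound}
The plan is to order a free interval of length $N$ with a field of size $O(1/N)$, even
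after the interaction is cut off at a range much smaller than $N$. We reach such a weak
field in small steps. By (\ref{concave}), one step loses only a little magnetization.
While the loss is small, the disagreement with the plus state is sparse, so it has cut
points. Behind these the system is in the plus state, and the loss is recovered. We begin
with the cost of cutting off the interaction.

\begin{lemma}\label{isolate}
Let $A\geq1$ and $\delta>0$. For all large enough $R$ and all $h\geq0$:
\begin{enumerate}
\item[(a)] $\mu^+_{W,R,h}\{M_B\leq(\theta-\delta)|B|\}\leq\delta$ for all intervals
$B\subset W$ with $|B|\geq R$ and $|W|\leq AR$;
\item[(b)] $\av{\sigma_0}^+_{[-n,n],R,h}\geq\theta-\delta$ for all $n\leq AR$.
\end{enumerate}
\end{lemma}

\proof By monotonicity we may take $h=0$. The couplings of length more than $R$ that meet
$W$ have total strength $O(A)$, so $\mu^+_{W,R,0}\leq e^{O(A)}\mu^+_{W,\infty,0}$. The last
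measure dominates the infinite volume plus state, and the ergodic theorem gives (a). In
(b) we may take $n=\lfloor AR\rfloor$. For $|x|\leq n$ we have
$\av{\sigma_0}^+_{[-n,n],R,0}\geq\av{\sigma_x}^+_{[-2n,2n],R,0}$. Average over $x$ and apply
(a) with $5A$ and $\delta/3$. \qed

Fix $\eps=\min(\eps_0/3,\theta/2)$. Then fix $r\geq1$ and $h_0>0$ such that
$\av{\sigma_0}^+_{[-r,r],\infty,h_0}\leq\theta+\eps$. For an interval $B$, write $B^\ell$
for the set of vertices within distance $\ell$ of $B$.

\begin{lemma}\label{screen}
There is a constant $C_0\geq2$ with the following property. Let $0<h\leq h_0$ and
$R\geq r$, and let $\ell\geq C_0\max(R,1/h)$ be an integer. Let $B$ and $\Lambda$ be
intervals with $B^{3\ell}\subset\Lambda$, and put $W=B^{2\ell}$. Suppose that
$\av{\sigma_x}^0_{\Lambda,R,h}\geq\theta-2\eps$ for all $x\in W$. Then the laws of the spins
in $B$ under $\mu^0_{\Lambda,R,h}$ and under $\mu^+_{W,R,h}$ are within $\eps/4$ in total
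variation.
\end{lemma}

\proof We use cluster swapping, as in \cite{sheffield,ahp}. Let $\sigma$ and $\sigma'$ be
independent, with laws $\mu^+_{W,R,h}$ and $\mu^0_{\Lambda,R,h}$. On $\Lambda$ put
$s=(\sigma-\sigma')/2$ and $t=(\sigma+\sigma')/2$. Then
$\sigma_x\sigma_y+\sigma'_x\sigma'_y=2s_xs_y+2t_xt_y$, and the field acts only on $t$. So,
given $t$, the restriction of $s$ to $\{x\in W:t_x=0\}$ is an Ising model with doubled
couplings and no field. Its boundary values on $\Lambda\setminus W$ lie in $\{0,1\}$.

Introduce its Edwards--Sokal edges: open each pair with $s_x=s_y\neq0$ and $|x-y|\leq R$
independently, with probability $1-e^{-2\beta J_{xy}}$. Let $\cK$ be the set of vertices
of $W$ connected to $\Lambda\setminus W$. Then $s=1$ on $\cK$, and the other clusters in
$W$ carry independent uniform signs. Flipping all of these preserves the joint law, and
exchanges $\sigma$ and $\sigma'$ on $W\setminus\cK$. Hence the total variation distance in
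question is at most $\pr\{\cK\cap B\neq\emptyset\}$, and
\begin{equation}\label{swap}
\pr\{x\in\cK\}=E[s_x]
=\tfrac12\big(\av{\sigma_x}^+_{W,R,h}-\av{\sigma_x}^0_{\Lambda,R,h}\big).
\end{equation}

Given the spins, the edges inside $S=\{x:s_x=1\}$ form a percolation as in Lemma
\ref{cut}. Let $d_x=d_x(\sigma,\sigma')$ be the probability defined there. It increases
with $\sigma$. So if $[x-r,x+r]\subset W$, its mean can only increase when $W$ is replaced
by $[x-r,x+r]$. Identity (\ref{swap}) for this smaller interval gives $E[d_x]\leq2\eps$.

Let $I$ be either of the two intervals of length $\ell$ adjacent to $B$, and let
$F=\sum_{x\in I}d_x$. This depends only on the spins in $I^\ell$. Changing a spin at $y$
changes $d_x$ by at most $1$ if $|x-y|\leq r$, and by at most
$\sum_{|z-x|\leq r}2\beta J_{zy}$ otherwise. So it changes $F$ by at most a constant
$D=D(r)$. With $Y=\sum_{y\in I^\ell}s_y$, both $DY+F$ and $DY-F$ are increasing functions of
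$(\sigma,-\sigma')$. By the FKG inequality their covariance is nonnegative (an observation
of Newman \cite{newman}). Together with (\ref{concave}), this gives
\[
\Var(F)\leq D^2\,\Var(Y)\leq D^2\ell/h .
\]
Thus $\pr\{F>3\eps\ell\}\leq D^2/(\eps^2C_0)$. When $F\leq3\eps\ell$, Lemma \ref{cut}
applies to $I$. If $\cK$ meets $B$, one of the two intervals is crossed. Therefore
\[
\pr\{\cK\cap B\neq\emptyset\}\leq\frac{2D^2}{\eps^2C_0}+4e^{-c_rC_0},
\]
which is at most $\eps/4$ for large $C_0$. \qed

In the next lemma it is essential that $C_1$ does not depend on $\eta$.

\begin{lemma}\label{weak}
Let $C_1=8C_0/\eps$ and $0<\eta\leq1$. For all small enough $h>0$,
\[
\av{\sigma_0}^0_{[-w,w],R,h}\geq\theta-\eps\qquad
\mbox{whenever }w\geq C_1/h\mbox{ and }R\geq\eta/h .
\]
\end{lemma}

\proof By (\ref{unique}) and Lemma \ref{isolate}(b), we can choose $R_*\geq r$ and $w_0$ so
that $\av{\sigma_0}^0_{[-w_0,w_0],R_*,h_0}\geq\theta-\eps$ and
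\begin{equation}\label{plus}
\av{\sigma_0}^+_{[-n,n],R,0}\geq\theta-\eps/2\qquad
\mbox{for all }R\geq R_*,\ n\leq2(2C_0/\eta+1)R .
\end{equation}
Define
\[
h_k=(1-\eps)^kh_0,\qquad R_k=\max\Big(R_*,\frac\eta{2h_k}\Big),\qquad
\ell_k=\lceil C_0\max(R_k,1/h_k)\rceil ,
\]
and $w_k=w_{k-1}+3\ell_k$ for $k\geq1$. We show by induction that
\begin{equation}\label{ind}
\av{\sigma_0}^0_{[-w_k,w_k],R_k,h_k}\geq\theta-\eps .
\end{equation}
This holds for $k=0$. Suppose that it holds for $k-1$, and let $|x|\leq2\ell_k$. By the
Griffiths inequalities and (\ref{concave}),
\[
\av{\sigma_x}^0_{[-w_k,w_k],R_k,h_k}
\geq(1-\eps)\av{\sigma_0}^0_{[-w_{k-1},w_{k-1}],R_{k-1},h_{k-1}}\geq\theta-2\eps .
\]
So Lemma \ref{screen} applies with $B=\{0\}$ and $\ell=\ell_k$. It shows that the left
side of (\ref{ind}) is within $\eps/2$ of $\av{\sigma_0}^+_{[-2\ell_k,2\ell_k],R_k,h_k}$.
Since $\ell_k\leq(2C_0/\eta+1)R_k$, the bound (\ref{plus}) completes the induction.

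For large $k$ we have $R_k=\eta/(2h_k)$ and $\ell_k=\lceil C_0/h_k\rceil$. Summing a
geometric series gives $w_k\leq4C_0/(\eps h_k)$ for large $k$. Given a small $h$, take $k$
with $h_k\leq h\leq2h_k$. Then $w\geq w_k$ and $R\geq R_k$, and (\ref{ind}) gives the
result. \qed

\noindent{\it Proof of Theorem \ref{main}, Part 1:}
Fix $0<\gamma<1/5$. Let $\Lambda=[1,N]$, and obtain $B$ by removing
$\lceil\gamma N\rceil$ vertices from each end. Put $K=(4C_0+C_1)/\gamma$, fix
$0<\tau\leq1/K$, and let
\[
h=K/N,\qquad R=\tau|B|,\qquad\ell=\lceil C_0/h\rceil .
\]
For large $N$, Lemma \ref{weak} with $\eta=\tau K/2$ shows that
$\av{\sigma_x}^0_{\Lambda,R,h}\geq\theta-\eps$ for all $x\in B^{2\ell}$. By Lemma
\ref{screen} and Lemma \ref{isolate}(a), for every $\delta>0$ the event
$\{M_B\geq(\theta-\delta)|B|\}$ has $\mu^0_{\Lambda,R,h}$-probability at least $1/2$ once $N$
is large. Since $\mu^0_{\Lambda,R,h}\leq e^K\mu^0_{\Lambda,R,0}$, its probability without the
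field is at least $c=e^{-K}/2$. This constant depends on neither $\delta$ nor $\tau$.

Let $\nu$ be a subsequential limit of the laws of the profile $X$ of the spins in $B$
under $\mu^0_{\Lambda,R,0}$. By (\ref{upper}) and the preceding paragraph,
\[
\nu\{|X|\leq\theta\mbox{ a.e.}\}=1,\qquad\nu\{X=\theta\mbox{ a.e.}\}\geq c .
\]
Now restore the couplings of length more than $R$ inside $B$, and call the resulting
measure $\tilde\mu$. Uniformly in the spins,
\[
\sum_{x,y\in B,\ y-x>R}J_{xy}\sigma_x\sigma_y
=\iint_{v-u>\tau}\frac{X(u)X(v)}{(v-u)^2}\,du\,dv+o(1).
\]
So along the same subsequence, the law of $X$ under $\tilde\mu$ converges to the
probability measure $\tilde\nu$ proportional to $e^{-\beta\Delta_\tau(X)/2}\,\nu$. As
$\Delta_\tau$ vanishes at $X=\theta$, the normalizing constant is at least $c$. Hence, for
$0<\delta\leq\theta$,
\[
\tilde\nu\Big\{\Big|\int X\Big|\leq\theta-\delta\Big\}
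\leq c^{-1}e^{-\beta\Phi(\delta,\tau)/2}.
\]
By the Griffiths inequalities, $\av{M_\Lambda^2}^0_{\Lambda,\infty,0}$ is at least the
mean of $M_B^2$ under $\tilde\mu$. Therefore
\[
\liminf_{N\to\infty}N^{-2}\av{M_\Lambda^2}^0_{\Lambda,\infty,0}
\geq(1-2\gamma)^2(\theta-\delta)^2\big(1-c^{-1}e^{-\beta\Phi(\delta,\tau)/2}\big).
\]
Let $\tau\to0$, using Lemma \ref{gain}, and then let $\delta,\gamma\to0$. The lower limit
is thus at least $\theta^2$. With (\ref{upper}), this gives $|M_\Lambda|/N\to\theta$.

Let $a_1\geq a_2\geq\cdots$ be the cluster sizes under $\phi_\Lambda$, divided by $N$. In the
Edwards--Sokal coupling, $(M_\Lambda/N)^2$ has conditional mean $\sum a_i^2$ and conditional
variance $4\sum_{i<j}a_i^2a_j^2$. So $\sum a_i^2\to\theta^2$ and $\sum a_i^4\to\theta^4$. Since
$\sum a_i^4/\sum a_i^2\leq a_1^2\leq\sum a_i^2$, we get $|\cC_N|/N\to\theta$. Applying
(\ref{upperC}) to $I_N$ and to the two intervals that form its complement finishes the
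proof. \qed

\section{Case $q=1$}
Let $G(\Lambda,R)$ be the graph formed by the edges of $G$ inside $\Lambda$ of length at
most $R$. Call a vertex {\em $r$-long} if it is connected in $G$ to a vertex at distance
more than $r$. The probability of this decreases to $\theta$ as $r\to\infty$.

\subsection{Upper bound}
If $|\cC_N|>2r+1$, then all vertices of $\cC_N$ are $r$-long. So (\ref{upperC}) holds for
$q=1$, by the ergodic theorem. We may again assume $\theta>0$, and it remains to show that
$|\cC_N|\geq(\theta-o(1))N$ in probability.

\subsection{Lower bound}
We no longer have the variance bound that follows from (\ref{concave}), and we use the
independence of disjoint intervals instead. Fix any
$0<\eps\leq\min(\eps_0/8,\theta/5)$. Call $x\in\Lambda=[1,N]$ {\em inner} if it is at distance
more than $\eps N$ from both ends. Let $C_x$ be its cluster in $G(\Lambda,R)$, and call $x$
{\em far} if $C_x$ contains a vertex at distance more than $\eps N/2$ from $x$.

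Let $R=\tau N$, with $\tau\leq\eps/2$ fixed. The event that no open edge of length more than
$R$ meets $\Lambda$ has probability $e^{-O(1/\tau)}$, and it is independent of
$G(\Lambda,R)$. On this event, every inner vertex whose cluster in $G$ is infinite is far.
By the ergodic theorem, for every $\xi>0$ and uniformly over intervals $I$ of inner
vertices,
\begin{equation}\label{far}
\pr\{I\mbox{ contains at least }\theta|I|-\xi N\mbox{ far vertices}\}\to1 .
\end{equation}

\begin{lemma}\label{mass}
There is $u_0=u_0(\eps)>0$ such that, with $R=\tau N$,
\[
\lim_{\tau\to0}\ \limsup_{N\to\infty}\ \max_{x\ \mathrm{inner}}\
\pr\{x\mbox{ is far},\ |C_x|<u_0N\}=0 .
\]
\end{lemma}

We first derive Part 2 from the lemma, which is proved afterwards.\medskip

\noindent{\it Proof of Theorem \ref{main}, Part 2:}
Let $B$ be the set of inner vertices, and fix $0<\xi<\theta/2$. By Lemma \ref{gain},
choose $\tau'$ so that $H=\Phi(\theta\xi/2,\tau')/2-1$ satisfies
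$2^{1/u_0}e^{-\beta H}\leq\xi$. Divide $B$ into $k$ intervals whose lengths differ by at most
one. Call $Z\subset B$ {\em $k$-regular} if it has density at least $\theta-1/k$ in each of
them. We claim that if $k$ and $N/k$ are large enough, then every partition of a $k$-regular
set into parts $Z_1,Z_2$ of size at least $\xi|B|/4$ satisfies
\begin{equation}\label{split}
\sum_{x\in Z_1,\ y\in Z_2,\ |x-y|>\tau'|B|}J_{xy}\geq H .
\end{equation}
If not, take counterexamples with $k,N/k\to\infty$, along which the profiles of the
indicators of $Z_1$ and $Z_2$ converge to $f_1$ and $f_2$. Then $\theta\leq f_1+f_2\leq1$ and
$\int f_i\geq\xi/4$. The function $X=\theta(f_1-f_2)/(f_1+f_2)$ satisfies
$|\int X|\leq\theta-\theta\xi/2$, and also $f_1\geq(\theta+X)/2$ and $f_2\geq(\theta-X)/2$. So
\[
f_1(u)f_2(v)+f_2(u)f_1(v)\geq\tfrac12\big(\theta^2-X(u)X(v)\big),
\]
and the sum in (\ref{split}) has a limit of at least $\Delta_{\tau'}(X)/2\geq H+1$. This
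contradiction proves the claim. Fix such a $k$, with $k\geq2/\xi$.

There are at most $1/u_0$ clusters of $G(\Lambda,\tau N)$ of size at least $u_0N$. Let $Z$ be
the part of their union that lies in $B$. By (\ref{far}), Lemma \ref{mass} and Markov's
inequality, we can fix $\tau<\tau'/2$ so that, for large $N$, $Z$ is $k$-regular with
probability at least $1-\xi$.

Now add the longer edges. Suppose that $Z$ is $k$-regular and that no cluster of
$G(\Lambda,\infty)$ contains $(\theta-\xi)|B|$ points of $Z$. Then the large clusters of
$G(\Lambda,\tau N)$ can be divided into two groups with no open edge between them, each
holding at least $\xi|B|/4$ points of $Z$. By (\ref{split}), this has conditional
probability at most $2^{1/u_0}e^{-\beta H}\leq\xi$. So $|\cC_N|\geq(\theta-\xi)|B|$ with
probability at least $1-2\xi$. Both $\xi$ and $\eps$ can be taken arbitrarily small. \qed

\noindent{\it Proof of Lemma \ref{mass}:}
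Choose $r$ with $\pr\{0\mbox{ is $r$-long}\}\leq\theta+\eps/2$. Put $T=\log(1/\eps)\geq1$ and
$\kappa=c_r\eps/(12T)$. Choose $\delta>0$ with $2(2\delta)^\eps\leq e^{-12T/\eps}$, and let
$u_0=\eps^2\delta$. Choose an integer $A_0\geq8/\eps$ with
$7\eps^{-1}e^{-TA_0}\leq\eps\delta/4$, and let $\eta=\kappa/A_0$.

Say that $(L,u)$ is {\em admissible} if $(2r+2)/L\leq u\leq u_0$ and if, with probability at
least $1-\delta$, the clusters of $G([1,L],\eta L)$ of size at least $uL$ together contain
at least $(\theta-3\eps)L$ vertices. The pair $(L,(2r+2)/L)$ is admissible for large $L$. To
see this, apply the ergodic theorem to the vertices that lie in a cluster of at least
$2r+2$ vertices formed by edges shorter than a large constant.

Let $(L,u)$ be admissible, let $N=AL$ with $A\geq8/\eps$ real, and let
$\eta L\leq R\leq\kappa L$. We claim that if $A$ stays bounded and $L$ is large enough, then
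for all inner $x$,
\begin{equation}\label{step}
\pr\{x\mbox{ is far},\ |C_x|<2uN\}\leq7\eps^{-1}e^{-TA}.
\end{equation}
The required size of $L$ does not depend on $u$ or $R$.

Mark the vertices of $\Lambda$ independently with probability $1-e^{-h}$, where $h=T/(uL)$.
This is the ghost field of \cite{ab}. Let $S$ be the set of vertices whose cluster in
$G(\Lambda,R)$ has no mark. Given $S$, the edges inside $S$ are independent and have their
original probabilities. Let $d_y$ be as in Lemma \ref{cut} for this percolation on $S$.

Cut $\Lambda$ into blocks of length $L$. In a block $Q$, consider the clusters $C$ of
$G(Q,\eta L)$ of size at least $uL$. Given the edges, the total size of the unmarked ones has
mean at most $e^{-T}L=\eps L$, and variance at most
$\sum_C|C|^2e^{-h|C|}\leq L/h\leq uL^2$. By Chebyshev's inequality and admissibility, the
marked ones have total size at least $(\theta-5\eps)L$ with probability at least $1-2\delta$.
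These events are independent for different blocks.

Let $I$ consist of $n=\lfloor\eps A/2\rfloor-1\geq\eps A/4$ consecutive blocks. The
probability that more than $\eps n$ of them fail is at most
$2^n(2\delta)^{\eps n}\leq e^{-3TA}$. With probability $1-o(1)$ as $L\to\infty$, $I$ contains
at most $(\theta+\eps)|I|$ vertices that are $r$-long. The vertices of the marked clusters
just considered are $r$-long and lie outside $S$. So, except with probability
$e^{-3TA}+o(1)$, the number of $r$-long vertices in $I\cap S$ is at most
\[
(\theta+\eps)|I|-(1-\eps)(\theta-5\eps)|I|\leq7\eps|I| .
\]
The conditional mean of this number given $S$ is at least $\sum_{y\in I}d_y$. By Markov's
inequality, $\sum_{y\in I}d_y\leq8\eps|I|$ except with probability
$\eps^{-1}(e^{-3TA}+o(1))$. When this bound holds, Lemma \ref{cut} shows that $I$ is crossed
inside $S$ with conditional probability at most $2e^{-c_rnL/R}\leq2e^{-3TA}$.

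If $x\in S$ is far, then its cluster crosses one of the two such intervals adjacent to the
block of $x$. Hence, for large $L$,
\[
E\big[e^{-h|C_x|};\ x\mbox{ is far}\big]=\pr\{x\in S,\ x\mbox{ is far}\}
\leq7\eps^{-1}e^{-3TA}.
\]
Since $2uNh=2TA$, the claim (\ref{step}) follows.

Apply (\ref{step}) with $A=A_0$ and $R=\eta N=\kappa L$. By (\ref{far}), with probability at
least $1-\delta/2$ there are at least $(\theta-5\eps/2)N$ inner far vertices. By Markov's
inequality, with probability at least $1-\delta/2$ at most $\eps N/2$ of them have
$|C_x|<2uN$. So $(A_0L,\min(2u,u_0))$ is admissible. Iterating from a large $L_0$, we find
that $(A_0^jL_0,u_0)$ is admissible for all large $j$.

Finally, let $\tau$ be small. For every large $N$ there is $L=A_0^jL_0$ with
$\eta L\leq\tau N\leq\kappa L$. Then $A=N/L$ lies in $[\eta/\tau,\kappa/\tau]$, and
(\ref{step}) bounds the probability in the lemma by $7\eps^{-1}e^{-T\eta/\tau}$. \qed

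\section{Case $\beta=\beta_c$}\label{critical}
The remaining ingredient is a finite size criterion with the sharp constant. It is a
version of the renormalization of \cite{ns,in}, and we follow \cite{dgt} in using
overlapping blocks. We give the proof, because we need a form that allows any density
$\rho$. Let $n$ divide $L$. A cluster of an interval of length $L$ is {\em $(\rho,n)$-spread}
if it has at least $\rho L/n$ vertices in each of the $n$ equal consecutive parts of the
interval.

\begin{lemma}\label{criterion}
Let $0<\rho<1$ and $\beta_0\rho^2>1$. There are $n$, $L_0$ and $\delta>0$ with the following
property. If $\beta\geq\beta_0$, and for some multiple $L\geq L_0$ of $n$
\begin{equation}\label{fsc}
\phi_{[1,L]}\{\mbox{there is a $(\rho,n)$-spread cluster}\}>1-\delta ,
\end{equation}
then $\theta(\beta)>0$.
\end{lemma}

\noindent{\it Proof of Theorem \ref{main}, Part 3:}
By (\ref{known}), it suffices to rule out $\beta_c\theta(\beta_c)^2>1$. If this inequality
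holds, choose $\rho<\theta(\beta_c)$ and $\beta_0<\beta_c$ with $\beta_0\rho^2>1$, and take
$n,L_0,\delta$ from the lemma. By Part 1 or Part 2 at $\beta=\beta_c$, condition (\ref{fsc})
holds for some multiple $L\geq L_0$ of $n$. For this fixed $L$, its left side is continuous
in $\beta$. So it also holds for some $\beta\in(\beta_0,\beta_c)$. Then $\theta(\beta)>0$, which
contradicts the definition of $\beta_c$. \qed

\noindent{\it Proof of Lemma \ref{criterion}:}
We use two properties of $\phi_\Lambda$. First, given all edges not inside a subinterval
$\Lambda'$, the edges inside $\Lambda'$ dominate $\phi_{\Lambda'}$ \cite{grimmett}. Second,
condition on all edges except those between two disjoint sets $U$ and $V$, and suppose that
each of these sets is already connected. Then
\begin{equation}\label{join}
\pr\{\mbox{no open edge joins $U$ to $V$}\}
\leq q\exp\Big(-\beta\sum_{x\in U,\,y\in V}J_{xy}\Big),
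\end{equation}
because these edges can change the number of clusters by at most one.

Choose $a\in(3/4,1)$ and $\kappa\in(0,1)$ so that $\zeta=\beta_0\rho^2a^3$ satisfies
$\zeta(1-\kappa)\geq1+\kappa$. For a large integer $A_0$, define
\[
A_j=2^jA_0,\qquad K_0=1,\quad K_{j+1}=A_jK_j,\qquad
a_0=1,\quad a_{j+1}=a_j-4A_j^{-\kappa}.
\]
We take $A_0$ large enough that $a_j>a$ for all $j$. We will choose $n$ and $\delta$ after
$A_0$, and then $L_0$ so that $J(k)\geq a/k^2$ for $k\geq L_0/n$.

Divide $\Z$ into intervals of length $L$, called {\em sites}. If the edges inside a site form
a $(\rho,n)$-spread cluster, select one by a fixed rule and call it the {\em core} of the
site. A {\em block} of level $j$ consists of $2K_j$ consecutive sites. It is {\em good} if the
edges inside it form a cluster that contains the cores of at least a fraction $a_j$ of its
sites, and {\em bad} otherwise. Let $u_j$ be the supremum of the conditional probability that
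such a block is bad, given the edges not inside it, over all conditionings and all
$\Lambda$ containing it. We show that $u_j\leq A_j^{-3}$.

By (\ref{fsc}) and domination, two adjacent sites both have cores with probability at least
$1-2\delta$. Applying (\ref{join}) to the cores gives
\[
u_0\leq2\delta+q\exp\Big(-\beta_0a\rho^2\sum_{2\leq i,i'\leq n}(i+i')^{-2}\Big).
\]
The sum diverges with $n$, so $u_0\leq A_0^{-3}$ for suitable $n$ and $\delta$.

Write $A=A_j$ and $K=K_j$. A block of level $j+1$ is a row of $2A$ groups of $K$ sites. Let
$B_i$, for $1\leq i\leq2A-1$, be the block of level $j$ made of groups $i$ and $i+1$. Since
$a_j>3/4$, the large clusters of two consecutive good blocks share a core. So if every $B_i$
is good, the big block is good. Blocks whose indices differ by at least $2$ are disjoint,
and the probability that two disjoint blocks are both bad is at most $2A^2u_j^2$.

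In the remaining case, some $B_i$ is bad and all $B_{i'}$ with $|i'-i|\geq2$ are good. Fix
$i$. The large clusters of the blocks with $i'\leq i-2$ form a connected set $U$ to the left
of $B_i$. Those with $i'\geq i+2$ form a connected set $V$ to its right. This event and the
sets $U,V$ do not depend on the edges that jump over $B_i$. Call
$B_{i-2},B_{i-4},\ldots$ the left {\em tiles} and $B_{i+2},B_{i+4},\ldots$ the right tiles.
The tiles are disjoint, and there are at least $A-2$ of them.

Let $m=\lceil A^{1-\kappa}\rceil$. If one side has fewer than $m$ tiles, the other side alone
provides a fraction $a_j-(m+1)/A\geq a_{j+1}$ of connected cores, and the big block is good.
Otherwise it is good as soon as an edge joins $U$ to $V$. Each tile has at least $2a\rho KL$
vertices of $U\cup V$. The distances between the $t$-th left tile and the $t'$-th right tile
lie between $2KL$ and $2(t+t'+1)KL$. Hence
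\[
\beta\sum_{x\in U,\,y\in V}J_{xy}\geq\zeta\sum_{t,t'=1}^m(t+t'+1)^{-2}
\geq(1+\kappa)\log A-O(1).
\]
Use (\ref{join}) and sum over $i$. For a constant $C$ that depends only on $\zeta$ and $q$,
\[
u_{j+1}\leq2A^2u_j^2+CA^{-\kappa}u_j\leq(2A^{-1}+CA^{-\kappa})A^{-3}\leq(2A)^{-3},
\]
provided that $A_0$ is large enough.

Thus, for $N=2K_jL$ and every $j$, we have $|\cC_N|\geq a\rho N$ with probability at least
$1/2$. By (\ref{upperC}), which holds for both values of $q$, this forces
$\theta(\beta)\geq a\rho$. \qed

\section{Concluding remarks and open questions}
We have shown that the inequality $\beta\theta^2\geq1$ of \cite{an,accn} is an equality at
the critical point, for the Ising model and for percolation. The critical point depends on
all the values $J(n)$, but the product $\beta_c\theta(\beta_c)^2$ does not. In particular, at
criticality the largest cluster of a free interval of length $N$ has
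$(\beta_c^{-1/2}+o(1))N$ vertices, with high probability.

The recursion of Section \ref{critical} works for every $q\geq1$. Our proof of Part 1 relies
on the GHS inequality, and that of Part 2 on independence, and we do not know for which
other $q$ the equality holds. Our estimates also give no rates. It is natural to ask for the
asymptotics of $\theta(\beta)-\theta(\beta_c)$ as $\beta\downarrow\beta_c$, which the
renormalization group suggests is of order $(\beta-\beta_c)^{1/2}$. Finally, returning to
the subject of \cite{cgs}, one may ask whether distances in $\cC_N$ grow like a power of $N$
that depends only on $\beta\theta(\beta)^2$. By Part 3, this power would then be the same at
the critical point of every $J$.

\end{document}
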